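\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\A}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathbb{G}}\newcommand{\N}{\mathbb{N}}\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}\newcommand{\cO}{\mathcal{O}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\e}{\varepsilon}\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\renewcommand{\DH}{\mathrm{DH}}\newcommand{\NA}{\mathrm{NA}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\PSH}{PSH}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
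\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{dfn}[prop]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title[Degenerate Mabuchi solitons]{Degenerate Mabuchi solitons and relative D-polystability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}

\begin{abstract}
We show that a Fano variety admits a weighted soliton if and only if it is polystable for the weight, where the weight is any continuous non-negative function and may vanish on an open set. This removes the positivity hypothesis from the existence theorem for Mabuchi solitons. We then show that every Fano variety has a canonical two-step degeneration to a generalized Mabuchi soliton. The first step is the optimal destabilizer for the Ricci-Calabi functional.
\end{abstract}

\tableofcontents

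\section{Introduction}

Let $X$ be a Fano manifold. A Mabuchi soliton \cite{Mab01} is a critical point of the Ricci-Calabi functional $R(\omega)=V^{-1}\int_X(e^\rho-1)^2\omega^n$, where $\rho$ is the normalized Ricci potential of $\omega\in c_1(X)$ and $V=\int_X\omega^n$. Take a maximal torus $T\subset\Aut(X)$, with moment polytope $P$ and Duistermaat-Heckman measure $\DH_T$. There is a unique affine function $g=\ell_X$ on $P$ such that
\begin{equation}\label{balanced}
\int_P g\,\DH_T=1,\qquad \int_P\chi\, g(\chi)\,\DH_T=0 .
\end{equation}
For this $g$, and in terms of the moment map $m_\phi$ of $\omega=dd^c\phi$, the soliton equation reads
\begin{equation}\label{soliton}
\MA_g(\phi):=g(m_\phi)V^{-1}\omega^n=\frac{e^{-\phi}}{\int_Xe^{-\phi}}=:\mu_\phi .
\end{equation}
A K\"ahler solution can exist only if $m_X:=\min_P\ell_X$ is positive.

Hisamoto \cite{His19} proved that a Mabuchi soliton exists if and only if $X$ is uniformly relatively D-stable. His definition includes the condition $m_X>0$ and the reductivity of the group preserving the extremal vector field. Han and Li \cite{HL23} treated klt varieties and arbitrary smooth positive $g$. After the finite generation theorems of \cite{LXZ22}, \cite{BLXZ23}, uniform stability can be replaced by polystability for such $g$; see \cite{Li21}.

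All these results require $g>0$, and this is a real restriction. Yao \cite{Yao22b} showed that relative D-semistability gives only $m_X\geq0$, and he found a relatively D-polystable toric orbifold with $m_X=0$ \cite{Yao22a}. The threefold $\P(\cO_{\P^2}\oplus\cO_{\P^2}(2))$ has $m_X<0$. In the toric case the optimal destabilizer is then a truncated affine function \cite{Yao22a}, \cite{CHT22}, so one is led to weights vanishing on an open set.

We therefore call any continuous $g\colon P\to[0,\infty)$ with $\int_Pg\,\DH_T=1$ a \emph{weight}. A \emph{$g$-soliton} is an invariant psh metric $\phi$ with $\int_Xe^{-\phi}<\infty$ which solves (\ref{soliton}) in the non-pluripolar sense. We say that $X$ is \emph{$g$-polystable} if the $g$-modified non-Archimedean D-energy is non-negative on $T$-equivariant special test configurations and vanishes only on products. Fano varieties are allowed klt singularities.

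\begin{thmA}
Let $X$ be a Fano variety, $T\subset\Aut(X)$ a torus, and $g$ a weight. Then $X$ admits a $g$-soliton if and only if it is $g$-polystable. The soliton is unique up to additive constants and automorphisms commuting with $T$.

In particular, a Fano manifold is relatively D-polystable if and only if $m_X\geq 0$ and (\ref{soliton}) has a weak solution for $g=\ell_X$.
\end{thmA}

As in \cite{Yao22b}, relative stability is tested here on configurations equivariant for a maximal torus, rather than for the whole group used in \cite{His19}.

Whatever the sign of $m_X$, exactly one function $g_X=(c-\langle\xi,\chi\rangle)_+$ satisfies (\ref{balanced}). Indeed, (\ref{balanced}) is the critical point equation of the convex function $\frac12\int_P(c-\langle\xi,\chi\rangle)_+^2\DH_T-c$ of $(c,\xi)$. This function is proper because $0$ is interior to $P$, and it is strictly convex at its minimum. We call $g_X$ the \emph{Mabuchi weight} and a $g_X$-soliton a \emph{generalized Mabuchi soliton}. If $m_X\geq0$ then $g_X=\ell_X$. If $m_X>0$ we recover the usual soliton.

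With this notion every Fano variety degenerates to a soliton. Put
\[
\gamma(X):=\sup_F\frac{\max\{-D^\NA(F),0\}}{\|F\|_2},
\]
where $F$ runs through all non-trivial test configurations. For smooth $X$ one has $\inf R=\gamma(X)^2$, and the supremum is attained by a geodesic ray \cite{His23}, \cite{Xia21}. We show that the optimal destabilizer is algebraic.

\begin{thmB}
Let $X$ be a Fano variety. There are a canonical quasi-monomial valuation $v$ and a number $a>0$ with the following properties.
\begin{enumerate}
\item If $\gamma(X)>0$, the filtration of $v$ truncated at $a$ attains $\gamma(X)$. Up to scaling, translation and equivalence it is the only filtration which does so. If $\gamma(X)=0$, then $v$ is trivial.
\item The graded ring of $v$ is finitely generated and defines a Fano variety $X_0$. This variety is semistable for its Mabuchi weight $g$, and $\gamma(X)^2=\int(g-1)^2\,\DH$.
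\item Equivariantly for the torus generated by $v$, the variety $X_0$ has a unique $g$-polystable special degeneration $X_\infty$ with vanishing modified D-energy. It admits a generalized Mabuchi soliton.
\end{enumerate}
\end{thmB}

Theorem B is the counterpart, for the Ricci-Calabi functional, of the K\"ahler-Ricci soliton degeneration of \cite{HL24}, \cite{BLXZ23}. That theory was extended to other functionals in \cite{Wang24}, again with positive weights. For toric varieties, (\ref{soliton}) is a real Monge-Amp\`ere equation of the type solved in \cite{BB13}.

Our approach is the variational one of \cite{BBJ21}. When $g$ vanishes, the modified energy no longer controls the Monge-Amp\`ere energy, and the entropy compactness used in \cite{His19}, \cite{HL23} is lost. As in \cite{DZ24} we take weak limits of geodesics instead, relying on the Demailly-Koll\'ar theorem for klt spaces \cite{DZ26}. The main step is Proposition \ref{extraction}, which turns such a limit into a single quasi-monomial valuation, using ideas of \cite{JM12} and the theorem of \cite{Xu20}. Finite generation then follows the method of \cite{LXZ22}, \cite{BLXZ23}. For the converse we need the equality case of Berndtsson's theorem \cite{Bern15}, \cite{BBEGZ19} for unbounded metrics on singular varieties. Theorem \ref{rigidity} proves it by a direct argument; see \cite{LSWZ26} for recent related work.

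We do not study the regularity of the soliton when $g$ vanishes, nor the convergence of the inverse Monge-Amp\`ere flow to $X_\infty$. We also do not decide whether $m_X=0$ occurs for a smooth $X$.

\section{Solitons and modified D-energy}

\subsection{Notation}

Let $X$ be a Fano variety of dimension $n$. Fix $r$ such that $rK_X$ is Cartier and the ring $R_\bullet=\bigoplus_{m\in r\N}R_m$, $R_m=H^0(X,-mK_X)$, is generated by $R_r$. A torus $T\subset\Aut(X)$ acts canonically on $R_\bullet$. Its characters are denoted by $\chi$, and $N(T)$ is the real span of its one-parameter subgroups. We normalize $\exp(t\xi)$ so that it pulls back $|s|^2$ to $e^{t\langle\xi,\chi\rangle}|s|^2$ for an eigensection $s$. A weight for $T$ is also regarded as a weight for any larger torus. We fix an equivariant log resolution $\pi\colon Y\to X$.

Let $\PSH$ be the space of psh metrics on $-K_X$ invariant under the compact part of $T$, with the $L^1$-topology. Fix a Fubini-Study metric $\phi_0\in\PSH$ with $\int_Xe^{-\phi_0}=1$, and put
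\[
\phi^{(k)}:=\max\{\phi,\phi_0-k\},\qquad L(\phi):=-\log\int_Xe^{-\phi}\in[-\infty,\infty).
\]
A path $\phi^t$ ($t\in I$) in $\PSH$ is \emph{psh} if $\phi^{\operatorname{Re}z}$ is psh on $X\times(I+i\R)$. We quote the following.

\begin{thm}\label{analysis}
\begin{enumerate}
\item \textup{(\cite{BP08}, \cite{HPS18}, applied on $Y$.)} Let $\Phi$ be a psh metric on $X\times U$, $U\subset\C$ a domain. Then $L(\Phi_z)$ is subharmonic or identically $-\infty$. Suppose that $H_z(s)=\int_X|s|^2e^{-(m+1)\Phi_z}$ is finite exactly on a fixed subspace of $R_m$ and is continuous there. Then the dual squared norm of any holomorphic section of the dual space is subharmonic.
\item \textup{(\cite{GZ15}.)} If $L(\phi)>-\infty$, then $e^{-p(\phi-\phi_0)}e^{-\phi_0}$ is integrable for some $p>1$.
\item \textup{(\cite{DZ26}, Theorem 1.1.)} $L\colon\PSH\to[-\infty,\infty)$ is continuous.
\end{enumerate}
\end{thm}

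\subsection{Modified Monge-Amp\`ere measure}

For bounded $\phi\in\PSH$, the measure $\MA_g(\phi)$ and its primitive $E_g$, normalized by $E_g(\phi_0)=0$, are linear in $g\in C^0(P)$. For $g=1$ they are the usual $\MA$ and $E$. For a weight $g$ they have the following properties.
\begin{enumerate}
\item[(M1)] $\MA_g(\phi)$ is a probability measure. It is local in the plurifine topology and continuous along uniformly bounded monotone sequences.
\item[(M2)] $E_g$ is monotone, concave, continuous along decreasing sequences and affine along bounded geodesics. Moreover $E_g(\psi)-E_g(\phi)\leq\int_X(\psi-\phi)\MA_g(\phi)$.
\item[(M3)] If $\xi\in N(T')$ for a torus $T'\supset T$, then $E_g(\exp(t\xi)^*\phi)=E_g(\phi)+t\int\langle\xi,\chi\rangle g\,\DH_{T'}$.
\end{enumerate}
These are proved in \cite{BWN14}, \cite{HL23} for positive $g$ and extend by linearity and uniform approximation. For arbitrary $\phi\in\PSH$ set
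\[
\MA_g(\phi):=\lim_k 1_{\{\phi>\phi_0-k\}}\MA_g(\phi^{(k)}),\qquad E_g(\phi):=\lim_kE_g(\phi^{(k)}).
\]
Then $\MA_g(\phi)$ has mass at most one. The extended $E_g$ is monotone, concave and continuous along decreasing sequences, hence upper semicontinuous. We also use \cite{BWN14}, Theorem 2.18:
\begin{enumerate}
\item[(M4)] If $g>0$ and $\mu$ is an invariant probability measure with $L^p$-density on $Y$, $p>1$, then $\MA_g(\psi)=\mu$ has a solution maximizing $E_g(\psi)-\int_X(\psi-\phi_0)d\mu$.
\end{enumerate}
The modified D-energy $D_g:=L-E_g$ is defined on $\{E_g>-\infty\}$. It has the same infimum there as on bounded metrics.

\begin{prop}\label{minimizer}
A metric $\phi$ is a $g$-soliton if and only if $D_g(\phi)$ is finite and minimal.
\end{prop}

\begin{proof}
In both directions $\mu:=\mu_\phi$ has $L^p$-density by Theorem \ref{analysis}(2). So $L^1$-convergence in $\PSH$ implies convergence in $L^1(\mu)$.

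Let $\phi$ be a soliton. Then $\MA_g(\phi^{(k)})=\mu$ on $\{\phi>\phi_0-k\}$, and the remaining mass is $\mu\{\phi\leq\phi_0-k\}=o(1/k)$. Applying (M2) to $\phi^{(k)}$ we find that $E_g(\phi)$ is finite and
\begin{equation}\label{tangent}
E_g(\psi)-E_g(\phi)\leq\int_X(\psi-\phi)d\mu ,
\end{equation}
first for bounded $\psi$ and then for all $\psi$. Fix a bounded $\psi$, and let $\phi^t$ be the decreasing limit of the geodesics from $\phi^{(k)}$ to $\psi$. Then $\phi-Ct\leq\phi^t\leq(1-t)\phi+t\psi$, the function $E_g(\phi^t)$ is affine, and $L(\phi^t)$ is convex. As $t\downarrow0$ the quotient $(\phi^t-\phi)/t$ decreases to some $u\in L^1(\mu)$. By (\ref{tangent}) and dominated convergence,
\[
E_g(\psi)-E_g(\phi)\leq\int_Xu\,d\mu=\frac{d}{dt}\Big|_{t=0^+}L(\phi^t)\leq L(\psi)-L(\phi).
\]

Conversely, let $\phi$ be a minimizer. Put $g_\e=(g+\e)/(1+\e)$ and solve $\MA_{g_\e}(\psi_\e)=\mu$ by (M4), with $\sup(\psi_\e-\phi_0)=0$. Along a sequence $\e\to0$ we have $\psi_\e\to\psi$. Since $E_{g_\e}(\psi_\e)\leq E_g(\psi_\e)/(1+\e)$ and $E_g$ is upper semicontinuous, $\psi$ maximizes $E_g-\int(\cdot-\phi_0)d\mu$. With Jensen's inequality we get
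\[
L(\psi)-L(\phi)\leq\int_X(\psi-\phi)d\mu\leq E_g(\psi)-E_g(\phi).
\]
Minimality forces equality in Jensen's inequality, so $\psi-\phi$ is constant.

Fix $h=g+\e'$. The set $\{u\in\PSH:\MA_h(u)\geq\mu\}$ contains $\psi_\e$ for $\e\leq\e'$. It is closed under monotone limits: pass to the limit in $\MA_h(u_j^{(k)})\geq1_{\{u_j>\phi_0-k\}}\mu$ by (M1), and then let $k\to\infty$. It is closed under maxima: apply locality to $\max\{u,u'+c\}$ for those $c$ with $\mu\{u=u'+c\}=0$, and let $c\downarrow0$. Hence it contains $\psi=\lim_{\delta\to0}(\sup_{\e\leq\delta}\psi_\e)^*$. Letting $\e'\to0$ gives $\MA_g(\psi)\geq\mu$, and the masses force equality.
\end{proof}

\subsection{Uniqueness of the soliton}

\begin{thm}\label{rigidity}
Let $\phi^t$ be a psh path on an open interval containing $0$, with $L(\phi^t)=0$ and $\int_X\MA(\phi^t)>0$ for all $t$. Then there are a torus $T'\supset T$ in $\Aut(X)$ and $\xi\in N(T')$ such that $\phi^t=\exp(t\xi)^*\phi^0$.
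\end{thm}

\begin{proof}
Write $z=t+iy$, $\Phi_z=\phi^t$ and $\mu_t=e^{-\phi^t}$.

\emph{Step 1.} For a prime divisor $E$ over $X$, the generic Lelong number $\ord_E\phi^t$ is concave in $t$. For almost all $t$ it equals the generic Lelong number of $\Phi$ along $E\times\{z\}_z$, so it is constant. By the valuative criterion of integrability (\cite{BBJ21}, Appendix B), the space $U\subset R_m$ on which $H_t(s)=\int_X|s|^2e^{-(m+1)\phi^t}$ is finite does not depend on $t$. Having positive mass, $\phi^0$ dominates the potential of a K\"ahler current on $Y$ (\cite{DX24}, Proposition 3.6). By Nadel vanishing, $U$ defines a birational map for large $m$. Fix such an $m$.

Let $z\mapsto Z_z\in U^d$ be holomorphic and put $W_z=Z_ze^{-m\phi^t/2}$, a map to $\C^d/U(1)$. Let $f$ be a smooth $U(1)$-invariant psh function on $\C^d$ with $0\leq f\leq C|\cdot|^2$. We claim that
\begin{equation}\label{subharmonic}
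z\mapsto\int_Xf(W_z)\,d\mu_t\quad\text{is continuous and subharmonic.}
\end{equation}
The set $\{|\lambda|^2e^{m\Phi}+\e f(\lambda Z_z)<1\}$ is a pseudoconvex Hartogs domain in the total space of $mK_X$. It therefore equals $\{|\lambda|^2e^{m\Phi_\e}<1\}$ for a psh metric $\Phi_\e$. The function $q=e^{m(\Phi_\e-\Phi)}$ satisfies $q=1+\e qf(W/\sqrt q)$. Thus $0\leq q-1\leq C\e|W|^2$ and $(q-1)/\e\to f(W)$. So the subharmonic functions $mL(\Phi_{\e,z})/\e$ converge to the integral in (\ref{subharmonic}), and are dominated by $C\int|W_z|^2d\mu_t$. For constant $Z$ this shows that $H_t(s)$ is convex in $t$, hence continuous. The claim follows by dominated convergence.

\emph{Step 2.} By (\ref{subharmonic}), squared $H$-norms of holomorphic sections of $U$ are subharmonic. By Theorem \ref{analysis}(1) the same is true of $U^*$. Diagonalize $H_{t_0}$ and $H_{t_1}$ simultaneously, and let $H'_t$ interpolate the eigenvalues exponentially. The maximum principle, applied to holomorphic sections of constant $H'$-norm, gives $H_t\leq H'_t$ on $[t_0,t_1]$. The dual argument gives the reverse inequality. Hence $U$ has a $T$-eigenbasis $s_1,\dots,s_d$, orthogonal for all $t$, with $H_t(s_i)=e^{-\lambda_it}$.

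Take $Z_z=(e^{\lambda_iz/2}s_i)_i$, so that $\int|W_z|^2d\mu_t=d$. Let $h\geq0$ be smooth and $U(1)$-invariant, with compact support in $\C^d\setminus\{0\}$. For small $\delta$ we may apply (\ref{subharmonic}) to $|\cdot|^2\pm\delta h$, so $\int h(W_z)d\mu_t$ is harmonic. By Harnack's inequality the measures $(W_z)_*\mu_t$ are mutually comparable, that is, bounded by constant multiples of each other.

In particular the closure of $[Z_z](X)$ in $\P^{d-1}$ is independent of $z$. So the diagonal matrices $(e^{\lambda_iz/2})$ induce birational maps $f_z$ of $X$ with $[Z_0]\circ f_z=[Z_z]$. Their Zariski closure is a torus $T''$, acting birationally and commuting with $T$. Comparability also shows that
\begin{equation}\label{harnack}
f_z^*\mu_0\text{ is comparable with }\mu_t,\qquad |W_0|\circ f_z=|W_z|\ \text{ a.e.}
\end{equation}

\emph{Step 3.} We show that $T''$ acts regularly. Let $A$ denote log discrepancy over $X$, and let $\Sigma$ be the set of prime divisors $E$ over $X$ with $A(E)-\ord_E\phi^0\leq1$. This number is determined by the singularity of $\mu_0$ along $E$, so the maps $f_{iy}$ preserve $\Sigma$ by (\ref{harnack}).

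The set $\Sigma$ contains all prime divisors of $X$, and only finitely many others. Indeed, Theorem \ref{analysis}(2) gives $\ord_E\phi^0\leq(1-c)A(E)$ with $0<c<1$, so $A\leq1/c$ on $\Sigma$. The multiplier ideal $\fb=\cJ(k\phi^0)$ on $Y$ satisfies $0\leq\ord_E\phi^0-\ord_E(\fb)/k\leq CA(E)/k$. So the log discrepancies $A(E)-\ord_E(\fb)/k$ are all at least $c/r$, and for large $k$ they are less than $1+c/r$ on $\Sigma$. Only finitely many exceptional divisors have this property (\cite{KM98}, Proposition 2.36).

Let $X'$ be a smooth projective $T''$-equivariant model. The finitely many elements of $\Sigma$ which do not lie on $X'$ are permuted by the divisible group $\{f_{iy}\}$, hence fixed. This group is Zariski dense in $T''$, so they can be extracted by equivariant blow-ups. We may thus assume that every prime divisor of $X$ lies on $X'$. Let $E\subset X'$ be contracted on $X$ and let $\sigma\in T''$. Then $\sigma(E)\sim E$, so the push-forward of $\sigma(E)$ to $X$ is effective and principal, hence zero. Therefore $T''$ acts on $X$ by isomorphisms in codimension one. It then acts on $R_\bullet$ and on $X=\Proj R_\bullet$.

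Finally, $f_z^*Z_0=J_zZ_z$ for a rational function $J_z$. By (\ref{harnack}), $\log|J_z|^2=m(f_z^*\phi^0-\phi^t)$ and this function is bounded. So it is constant, and it vanishes because $L=0$. Take $T'=TT''$.
\end{proof}

\begin{cor}\label{uniqueness}
Two $g$-solitons differ by a constant and an automorphism commuting with $T$.
\end{cor}

\begin{proof}
Normalize the solitons $\phi^0,\phi^1$ by $L=0$; they then have the same energy $E_g$. Let $\phi^t$ be the decreasing limit of the geodesics joining their truncations. Then $E_g(\phi^t)$ is constant and $L(\phi^t)\leq0$. By Proposition \ref{minimizer}, each $\phi^t$ is a soliton with $L=0$, and in particular has positive mass. Theorem \ref{rigidity} gives $\phi^t=\exp(t\xi)^*\psi$ for $0<t<1$ and some $\psi$. Convexity in $t$ gives $\psi\leq\phi^0$. Since $L(\psi)=L(\phi^0)$, we get $\psi=\phi^0$. The other endpoint is the same.
\end{proof}

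\section{Relative D-stability}

\subsection{Filtrations and associated concave functions}

In this section valuations and filtrations are $T$-invariant, and valuations have finite log discrepancy. The trivial valuation counts as both divisorial and quasi-monomial. A filtration of $R_\bullet$ is multiplicative and linearly bounded, and $F(s)$ is the order of a section $s$. On $R_m$ we put $(F+c)(s)=F(s)+mc$ and $(F\wedge c)(s)=\min\{F(s),mc\}$. A valuation is identified with its filtration. A test configuration is identified with a finitely generated filtration with rational values, up to normalization.

Let $v$ be quasi-monomial. Order eigensections first by their character, then by $v$, and then by a flag refining $v$. This gives a valuation $\nu$ with values in $\Z^n$ and one-dimensional leaves. Let $\Delta_v$ be its Okounkov body; integrals without a measure are taken against its normalized Lebesgue measure. Each filtration has a concave transform $G_F$ on $\Delta_v$ \cite{BC11}, with $F(s)\leq mG_F(\nu(s)/m)$. The functions $\chi$ and $G_v$ are \emph{affine}, and $v(s)=mG_v(\nu(s)/m)$ for eigensections.

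Over eigenbases of $R_m$ compatible with $v$ and $F$, the distribution of $m^{-1}(\chi,v,F)$ converges to the law of $(\chi,G_v,G_F)$. In particular the law of $(\chi,G_F)$ does not depend on $v$. Two filtrations are \emph{equivalent} if their concave transforms agree almost everywhere, and $\|F\|_2$ is the standard deviation of $G_F$. There is $\alpha\in(0,1]$ such that every valuation $u$ satisfies
\begin{equation}\label{alpha}
\inf G_u=0,\qquad \alpha\sup G_u\leq A(u);
\end{equation}
see \cite{BJ20}, \cite{BLXZ23}. We put
\[
E_g^\NA(F):=\int g(\chi)G_F,\qquad L^\NA(F):=\inf\{A(u)+c: F\leq u+c\},
\]
\[
D_g^\NA:=L^\NA-E_g^\NA,\qquad \beta_g(u):=A(u)-E^\NA_g(u),
\]
and omit $g$ when $g=1$. For a test configuration the infimum is attained by a divisorial $u$ \cite{BHJ17}. Any filtration is approximated from below by test configurations whose concave transforms converge boundedly almost everywhere \cite{BC11}. The geodesic of filtrations from $v+c$ to $F$ has concave transform $(1-t)(G_v+c)+tG_F$, and $L^\NA$ is convex along it (\cite{BLXZ23}, \S3).

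\begin{thm}[\cite{Berm16}, \cite{HL23}]\label{slope}
A test configuration $F$ and a bounded $\phi\in\PSH$ define a geodesic ray $\phi^t$ from $\phi$, monotone in $F$ and in $\phi$. It satisfies $t\inf G_F\leq\phi^t-\phi\leq t\sup G_F$ and
\[
E_g(\phi^t)=E_g(\phi)+tE_g^\NA(F),\qquad L(\phi^t)\leq L(\phi)+tL^\NA(F).
\]
If $F$ is generated by sections $s_j$ spanning $R_p$, with assigned orders $w_j$, then $\phi^t=\frac1p\log\sum e^{tw_j}|s_j|^2+O(1)$.
\end{thm}

The next lemma recovers a valuation from the region where $g$ is positive.

\begin{lem}\label{continuation}
Let $v,v'$ be quasi-monomial. If $G_{v'}+c'=G_v+c$ on a subset of $\Delta_v$ of positive measure, then $v'=v$ and $c'=c$.
\end{lem}

\begin{proof}
A concave function which agrees with an affine one on a set of positive measure lies below it. Hence $v'(s)+mc'\leq v(s)+mc$ for all eigensections. The hypothesis depends only on the joint law of $(G_v,G_{v'})$, so it is symmetric in $v$ and $v'$.
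\end{proof}

\subsection{Special valuations}

A quasi-monomial $v$ is \emph{special} if $\gr_vR_\bullet$ is finitely generated and $X_v:=\Proj\gr_vR_\bullet$ is a Fano variety. The grading by $v-A(v)$ is then given by a vector $\xi_v$ for the canonical action on $X_v$. We let $T_v$ be the torus generated by $T$ and $\xi_v$. Thus
\begin{equation}\label{futaki}
\beta_g(v)=-\int\langle\xi_v,\chi\rangle\, g\,\DH_{T_v}.
\end{equation}
Special test configurations correspond to special $v$ with $\xi_v$ rational, and their invariant $D_g^\NA$ is $\beta_g(v)$. Products correspond to the valuations $\wt_\xi$, with $\xi\in N(T')$ for a torus $T'\supset T$ in $\Aut(X)$.

We use two standard facts on initial ideals; see \cite{LXZ22}, Lemma 2.10, and \cite{LWX21}, \cite{HL24}.
\begin{enumerate}
\item[(S1)] Every $\xi\in N(T_v)$ near $\xi_v$ is $\xi_{v'}$ for a special $v'$ with $X_{v'}\simeq X_v$.
\item[(S2)] Let $u$ be a $T_v$-invariant special valuation on $X_v$. For small $\e>0$ there is a special valuation $v_\e$ on $X$ with $X_{v_\e}\simeq(X_v)_u$ and $\xi_{v_\e}=\xi_v+\e\xi_u$.
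\end{enumerate}

\begin{dfn}
$X$ is $g$-semistable if $\beta_g\geq0$ on all $T$-equivariant special test configurations. It is $g$-polystable if moreover equality holds only for products.
\end{dfn}

A \emph{complement} is an effective $\Gamma\sim_\Q-K_X$ with $(X,\Gamma)$ log canonical. A valuation $v$ is an \emph{lc place} of $\Gamma$ if $v(\Gamma)=A(v)$. The following lemma is the argument of \cite{LXZ22}, \S3.

\begin{lem}\label{complement}
Let $D\geq0$ be a $\Q$-divisor. Let $D_m\geq D$ be $\Q$-divisors with $(X,D_m)$ klt and $-K_X-D_m$ ample. Let $v_1,\dots,v_l$ be quasi-monomial with $v_i(D_m)\to A(v_i)$. Then all $v_i$ are lc places of one complement $\Gamma\geq D$.
\end{lem}

\begin{proof}
Each $v_i$ is interior to a simplicial cone of monomial valuations whose dimension is the rational rank of $v_i$. On this cone the functions $A(u)-u(D_m)$ are convex, homogeneous, and lie between $0$ and $A$. So they are uniformly Lipschitz near the ray through $v_i$. By Diophantine approximation (\cite{LX18}, Lemma 2.7), $v_i$ lies in the cone spanned by integral points arbitrarily close to that ray. Given $\e>0$, we thus obtain divisors $E_j$, whose cones contain the $v_i$, with $A(E_j)-\ord_{E_j}D_m<\e$ for large $m$.

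By \cite{BCHM10} there is a $\Q$-factorial model $X'$ of Fano type extracting exactly the exceptional $E_j$. Let $D'$ be the strict transform of $D$ with the $E_j$ removed. Then $(X',D'+(1-\e)\sum E_j)$ has a $\Q$-complement. By \cite{LXZ22}, Lemma 3.2, so does $(X',D'+\sum E_j)$, provided $\e$ is smaller than a constant depending only on $n$ and the coefficients of $D$. Its push-forward $\Gamma$ has the $E_j$ as lc places. By convexity it also has the $v_i$.
\end{proof}

\begin{thm}\label{fg}
Let $v$ be quasi-monomial and $0<\delta\leq1$. Let $h\geq0$ be a continuous function of $(\chi,G_v)$ on $\Delta_v$ with $\int h=1$. Assume that $A(u)\geq\delta\int hG_u$ for all divisorial $u$, and that $A(v)\leq\delta\int hG_v$. Then $v$ is special.
\end{thm}

\begin{proof}
Take an equivariant log smooth model $(Y',E)$ on which $v$ is monomial. Write the pull-back of $-kK_X$ as $H+\dv\theta$, with $H$ very ample and $\theta$ an eigensection. Let $s_0$ be an eigenvector minimizing $v$ in $\theta H^0(Y',H)\subset R_k$. Let $F(s)$ be the largest power of $s_0$ dividing $s$.

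Choose an eigenbasis $(s_i)$ of $R_m$ compatible with $v$ and $F$. Let $h_i\geq0$ be a rational number within $1/m$ of $h(\chi_i/m,v(s_i)/m)$, and put
\[
B_m:=\frac{\sum h_i\dv s_i}{m\sum h_i}\sim_\Q-K_X .
\]
Then $v(B_m)\to\int hG_v$. Also $B_m\geq(\int hG_F-o(1))\dv s_0$. The last integral is positive, since $G_F$ is concave, non-negative and not zero, and hence positive in the interior of $\Delta_v$.

Let $u$ be a valuation. On each piece of $\gr_vR_m$ with fixed $\chi$ and $v$, the sum of the $u(s_i)$ is at most the sum of the jumping numbers of the filtration induced by $u$. That sum is at most $\sum mG_u(x/m)$, where $x$ runs through the values of $\nu$ on the piece. Concave functions with values in $[0,1]$ are equicontinuous on compact subsets of the interior of $\Delta_v$. As in \cite{BJ20}, \S2, we conclude from (\ref{alpha}) that
\[
u(B_m)\leq\int hG_u+o(1)A(u)\quad\text{uniformly in }u .
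\]
Since $B_m$ is invariant, $(X,\delta_mB_m)$ is klt for suitable rational $\delta_m<\delta$ tending to $\delta$. It follows that $v(\delta_mB_m)\to A(v)$. By Lemma \ref{complement}, $v$ is an lc place of a complement $\Gamma\geq\e\dv s_0$.

Replace $\e\dv s_0$ in $\Gamma$ by $\e\dv s$, for a general $s\in\theta H^0(Y',H)$. The pair stays log canonical, and $v(s)=v(s_0)$. So $v$ is a monomial lc place of a complement whose strict transform contains an ample $\Q$-divisor passing through no stratum of $(Y',E)$. By \cite{LXZ22}, Theorem 4.2, this is equivalent to $v$ being special.
\end{proof}

\section{Variational approach and proof of Theorem A}

\subsection{Demailly type approximation}

For a psh ray $\Psi=(\psi^t)_{t>0}$ put $\hat E_g(\Psi):=\liminf_{t\to\infty}E_g(\psi^t)/t$.

\begin{prop}\label{extraction}
Let $\Phi=(\phi^t)$ be a psh ray with $\phi^t\leq\phi_0+Ct$ and $L(\phi^t)\leq\kappa t$. Assume $\hat E_{g_0}(\Phi)>-\infty$, where either $g_0=1$ or $g_0$ is a weight with $\beta_{g_0}\geq0$ on all valuations. Then there is an invariant quasi-monomial valuation $v$ with the following properties.
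\begin{enumerate}
\item For every weight $g$, every $c\in\R$, and every psh ray with $\psi^t\leq\min\{\phi^t,\phi_0+ct\}$,
\[
\hat E_g(\Psi)\leq\int g\min\{c,\;G_v-A(v)+\kappa\}.
\]
\item If $v=\wt_\xi$ with $\xi\in N(T)$, then $\limsup_{t\to\infty}t^{-1}\sup_X(\exp(-t\xi)^*\phi^t-\phi_0)\leq\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Adding a linear function of $t$ and rescaling $t$, we may assume $\phi^t\leq\phi_0$, $\kappa=-1$ and $c\leq0$. With $t=-\log|\tau|^2$, the rays extend to psh metrics on $X\times\D$.

\emph{Step 1: the valuation.} Since $\int^\infty e^{-t-L(\phi^t)}dt=\infty$, the measure $e^{-\Phi}$ is not locally integrable on $X\times\D$. By the valuative criterion there are divisorial valuations $w_j$ over $X\times\A^1$ with $A(w_j)=1$ and $\liminf w_j(\Phi)\geq1$. Here $w_j(\Phi)$ is the generic Lelong number.

The multiplier ideals $\fb_m=\cJ(m\Phi)$ on $Y\times\D$ extend to $T\times\G_m$-invariant ideals on $Y\times\A^1$. Log discrepancies over $Y\times\A^1$ are at most $CA$, because $X$ is klt. So Demailly's estimate gives $w_j(\fb_m)\geq mw_j(\Phi)-C$. The space of semivaluations centered on $Y\times\A^1$ is compact and $A$ is lower semicontinuous \cite{JM12}. A limit point $w$ is therefore a non-trivial valuation with $A(w)\leq1$ and $w(\fb_m)\geq m-C$ for all $m$.

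By \cite{Xu20}, the log canonical threshold of the valuation ideals of $w$ on $X\times\A^1$ is computed by a quasi-monomial valuation $w'$. After scaling, $w'\geq w$ on $\cO_{X\times\A^1}$ and $A(w')\leq A(w)$. Now take the Gauss extension of $w'$ to $(T\times\G_m)\times(X\times\A^1)$ and restrict it along the action morphism. The result is invariant and quasi-monomial, and it agrees with $w'$ on eigensections. Its log discrepancy is at most $A(w')$, since the action morphism is smooth. It has the form $\tau^\lambda s\mapsto v(s)+b\lambda$, with $v$ quasi-monomial, $b\geq0$, $(v,b)\neq0$ and $A(v)+b\leq1$. We have shown that
\begin{equation}\label{key}
v(s)+b\lambda\geq m(A(v)+b)-C
\end{equation}
whenever $s\in R_\bullet$ is an eigensection and $\tau^\lambda s$ lies in $\fb_m$.

\emph{Step 2: test configurations above $\Psi$.} Fix a sufficiently ample linearized $H$ on $Y$, with an invariant positive metric $\phi_H$. By Nadel vanishing, $\cJ(m\Psi)\otimes(H-m\pi^*K_X)$ is generated by finitely many eigensections $\tau^{\lambda_i}e_i$. By the Ohsawa-Takegoshi theorem,
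\[
m\psi^t+\phi_H\leq\log\sum e^{-\lambda_it}|e_i|^2+O(1)\qquad(t\geq1);
\]
compare \cite{BBJ21}, \S5. Note that $\cJ(m\Psi)\subset\fb_m$ and $-\lambda_i\leq mc+1$.

Fix a non-zero eigensection $\theta$ of $-k_0\pi^*K_X-H$, scaled so that $\phi_\theta:=(\phi_H+\log|\theta|^2)/k_0\leq\phi_0$. For $k>k_0$ put
\[
y:=\tfrac{k_0}{k}\phi_\theta+(1-\tfrac{k_0}{k})\phi_0,\qquad p:=m+k,\qquad\e:=k/p .
\]
Let $B$ be a large integer. Let $F$ be generated by the following sections of $R_p$: the products of $\theta e_i$ with an eigenbasis of $R_{k-k_0}$, with order $-\lambda_i$; and an eigenbasis of $R_p$, with order $-pB$. By Theorem \ref{slope} the ray $u^t$ of $F$ satisfies, up to $O(1)$,
\begin{equation}\label{domination}
u^t\geq\max\{(1-\e)\psi^t+\e y,\ \phi_0-Bt\}\geq(1-\e)\psi^t+\e\,y^{(Bt/\e)} .
\end{equation}
As $j\to\infty$ we have
\[
-E(y^{(j)})\leq\int_X(\phi_0-y^{(j)})\MA(y^{(j)})=j\Big(1-\int_X\MA(y)+o(1)\Big),
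\]
and $\int_X\MA(y)\geq(1-k_0/k)^n$. Moreover $E_g\geq(\max g)E$ on metrics below $\phi_0$. Concavity of $E_g$ now gives
\begin{equation}\label{lower}
E_g^\NA(F)\geq\hat E_g(\Psi)-(\max g)\,Bnk_0/k .
\end{equation}

\emph{Step 3: conclusion.} Suppose $b>0$, and rescale so that $b=1$. Take $B\geq\max\{A(v)+1,-c\}$. By (\ref{key}) the generators of $F$, and hence $F$ itself, satisfy
\begin{equation}\label{upper}
F\leq(v-A(v)-1)\wedge c+o(1)\qquad(m\to\infty,\ k\text{ fixed}).
\end{equation}
Letting $m\to\infty$ and then $k\to\infty$ in (\ref{lower}) proves (1).

For (2) take $\Psi=\Phi$ and $c=0$. By (\ref{upper}), $\exp(-t\xi)^*u^t\leq\phi_0-(1-o(1))t+O(1)$. Also $\exp(-t\xi)^*y\geq y-Ct$, with $C$ independent of $k$ and $m$. Pull back the first inequality of (\ref{domination}) by $\exp(-t\xi)$ and integrate against $\MA(\phi_0)$. The supremum of $\phi-\phi_0$ exceeds its mean by a bounded amount on $\PSH$. So (2) follows as $m\to\infty$.

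It remains to exclude $b=0$. In that case $v$ is non-trivial, and (\ref{key}) gives $v(s)+b'\lambda\geq mA(v)-C$ for every $b'>0$. The same argument, with $B\geq A(v)/b'$, yields
\[
\hat E_{g_0}(\Phi)\leq\int g_0\min\{0,(G_v-A(v))/b'\}.
\]
Letting $b'\to0$ shows $G_v\geq A(v)$ on $\{g_0>0\}$. If $\beta_{g_0}(v)\geq0$, equality holds on this open set, so the affine function $G_v$ is constant. In both cases $G_v\geq A(v)>0$ on all of $\Delta_v$. This contradicts (\ref{alpha}).
\end{proof}

\subsection{Convergence of weak geodesics}

Let $\phi_j^t$ be psh paths on intervals exhausting $(0,\infty)$, with $-C(t+1)\leq\sup_X(\phi_j^t-\phi_0)\leq Ct$. They are convex in $t$ and locally bounded in $L^1$. So a subsequence converges, for each $t$, to a psh ray $\phi^t$. The functionals $L$ and $\sup_X(\cdot-\phi_0)$ pass to the limit, and $E_g(\phi^t)\geq\limsup E_g(\phi_j^t)$. We call $\phi^t$ a \emph{limit ray}.

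\begin{prop}\label{semistable}
If $X$ is $g$-semistable, then $\beta_g\geq0$ on all invariant valuations and $D_g^\NA\geq0$ on all invariant filtrations.
\end{prop}

\begin{proof}
Let $\delta$ be the infimum of $A/E_g^\NA$ over non-trivial divisorial valuations. It is positive by (\ref{alpha}). If $\delta\geq1$, then $D_g^\NA\geq0$ on test configurations, and both assertions follow by approximation.

Suppose $\delta<1$. Choose $v_j$ with $A(v_j)=1$, and test configurations $0\leq F_j\leq v_j$ with $E_g^\NA(F_j)\to1/\delta$. A limit of their rays from $\phi_0$ satisfies
\[
\phi_0\leq\phi^t\leq\phi_0+t/\alpha,\qquad L(\phi^t)\leq t,\qquad E_g(\phi^t)\geq t/\delta .
\]
Take $v$ from Proposition \ref{extraction}, with $g_0=1$ and $\kappa=1$. Part (1) for $\Psi=\Phi$ gives $E_g^\NA(v)\geq A(v)+1/\delta-1$. For the constant ray $\phi_0$, the weight $1$ and $c=0$, it gives $A(v)\leq1$. Hence $\beta_g(v)<0$ and $A(v)\leq\delta E_g^\NA(v)$. By Theorem \ref{fg}, $v$ is special. By (S1) and (\ref{futaki}), a nearby special test configuration has $\beta_g<0$, a contradiction.
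\end{proof}

Put $J_{g,T}(\phi):=\inf_{\sigma\in T}\sup_X(\sigma^*\phi-\phi_0)-E_g(\phi)$.

\begin{prop}\label{coercive}
If $T$ is maximal and $X$ is $g$-polystable, then $D_g\geq\e J_{g,T}-C$ on bounded metrics, for some $\e,C>0$.
\end{prop}

\begin{proof}
By (\ref{futaki}) for $\wt_{\pm\xi}$ and by (M3), the functionals $E_g$ and $D_g$ are $T$-invariant. Suppose that $D_g(\phi_j)\leq J_{g,T}(\phi_j)/j-j$. Using $T$ and constants we arrange
\[
\sup_X(\phi_j-\phi_0)=0,\qquad\sup_X(\sigma^*\phi_j-\phi_0)\geq-1\quad(\sigma\in T).
\]
Then $t_j:=-L(\phi_j)\geq j-(1-1/j)E_g(\phi_j)$. Let $\phi_j^t$ ($0\leq t\leq t_j$) be the geodesic from $\phi_0$ to $\phi_j$. It lies between $\phi_j$ and $\phi_0$. So a limit ray satisfies
\[
\phi^t\leq\phi_0,\qquad L(\phi^t)\leq-t,\qquad E_g(\phi^t)\geq-t,\qquad\sup_X(\sigma^*\phi^t-\phi_0)\geq-1 .
\]
By Proposition \ref{semistable}, we may apply Proposition \ref{extraction} with $g_0=g$ and $\kappa=-1$. Part (1) gives $\beta_g(v)\leq0$. Part (2) shows that $v$ is not of the form $\wt_\xi$. By Theorem \ref{fg}, $v$ is special, and $\xi_v\notin N(T)$.

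By (S1), the linear function (\ref{futaki}) is non-negative near $\xi_v$ in $N(T_v)$. It vanishes at $\xi_v$, so it vanishes identically. A nearby rational vector outside $N(T)$ gives a special test configuration with $\beta_g=0$. It is not a product because $T$ is maximal. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem A}

Uniqueness is Corollary \ref{uniqueness}. Suppose that $X$ is $g$-polystable. It remains so for a maximal torus containing $T$, so we may assume $T$ maximal. By Proposition \ref{coercive}, there is a minimizing sequence for $D_g$ with $\sup_X(\phi_j-\phi_0)=0$ and $E_g(\phi_j)\geq-C$. Since $L$ is continuous and $E_g$ is upper semicontinuous, any limit is a minimizer. It is a soliton by Proposition \ref{minimizer}.

Conversely, let $\phi\leq\phi_0$ be a soliton. Let $v$ define a special test configuration $F=v-A(v)$, and let $\psi^t$ be its ray from $\phi_0$. Then $L^\NA(F)\leq0$ and $E_g^\NA(F)=-\beta_g(v)$. Since $D_g$ is bounded below, Theorem \ref{slope} gives $\beta_g(v)\geq0$.

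Assume $\beta_g(v)=0$. Let $\phi^t\leq\psi^t$ be the decreasing limit of the rays of $F$ from $\phi^{(k)}$. Then $E_g(\phi^t)=E_g(\phi)$ and $L(\phi^t)\leq L(\phi)$. So all $\phi^t$ are solitons and $L(\phi^t)$ is constant. By Theorem \ref{rigidity}, $\phi^t=\exp(t\xi)^*\phi'$ for $t>0$, where $e^{-\phi'}$ is integrable.

The metrics $\exp(-t\xi)^*\psi^t$ lie above $\phi'$ and have $L\leq0$. They are uniformly bounded above. Otherwise a subsequence would tend to $+\infty$ almost everywhere, and $L$ would tend to $+\infty$ by dominated convergence. Thus $\psi^t\leq\exp(t\xi)^*\phi_0+C$, which means $F\leq\wt_\xi-A(\wt_\xi)$. Both filtrations have $E_g^\NA=0$, the second by (M3). So their concave transforms agree on $\{g>0\}$. Lemma \ref{continuation} gives $v=\wt_\xi$, and $X$ is $g$-polystable.

For the last assertion we compare special and arbitrary test configurations. Let $X$ be $g$-polystable and $D_g^\NA(F)=0$. Take any divisorial $u$ with $F\leq u+c$ and $A(u)+c=L^\NA(F)$. Then $0=D_g^\NA(F)\geq\beta_g(u)\geq0$. By Theorem \ref{fg} and polystability,
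\begin{equation}\label{equality}
u\text{ defines a product, and }G_F=G_u+c\text{ on }\{g>0\}.
\end{equation}
If $m_X\geq0$, the weight $\ell_X$ is positive in the interior of $P$. Then (\ref{equality}) says that $F$ is equivalent to a product, so its normalization is a product. Thus $\ell_X$-polystability is relative D-polystability in the usual sense: $D^\NA_{\ell_X}\geq0$ on all normal ample $T$-equivariant test configurations, with equality only for products. Finally, a relatively D-semistable Fano manifold has $m_X\geq0$ by \cite{Yao22b}, Theorem 1.1. \qed

\section{Optimal degeneration and proof of Theorem B}

We start with the trivial torus. Define
\[
Q(F):=L^\NA(F)+\tfrac12\int(1-G_F)_+^2-\tfrac12 .
\]
We have $Q(F\wedge1)\leq Q(F)\leq D^\NA(F)+\frac12\int G_F^2$, with equality on the right exactly when $G_F\leq1$. Minimizing the right-hand side over translations and scalings gives
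\begin{equation}\label{infQ}
\inf Q=-\tfrac12\gamma(X)^2 .
\end{equation}
By approximation, the infimum is the same over test configurations and over all filtrations. For a valuation $v$ and $a\in\R$ put
\[
Q(v,a):=A(v)-a+\tfrac12+\tfrac12\int(a-G_v)_+^2\ \geq\ Q(v+1-a).
\]

\subsection{The minimizing valuation}

\begin{prop}\label{minimum}
There is a quasi-monomial $v$ and $a\in\R$ with $Q(v,a)=\inf Q$.
\end{prop}

\begin{proof}
Take a minimizing sequence of test configurations with $G_{F_j}\leq1$, and put $x_j=1-L^\NA(F_j)\geq0$. Write $F_j\leq u+c$ with $u$ divisorial and $A(u)+c=1-x_j$. On $\Delta_u$ the function $G_u$ is affine. By (\ref{alpha}) and a homothety, $\{G_u\leq A(u)\}$ has measure at least $\alpha^n$. On this set $1-G_{F_j}\geq x_j$, so
\[
Q(F_j)\geq\tfrac12-x_j+\tfrac12\alpha^nx_j^2 .
\]
Hence $x_j$ and $\int G_{F_j}^2$ are bounded. Passing to a subsequence, $L^\NA(F_j)\to\kappa$, and the laws of $G_{F_j}$ converge to a measure $\vartheta$, together with their first moments.

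For rational $c\leq1$ the filtration $F_j\wedge c$ is a test configuration. By a diagonal argument we take limits $\Psi_c$ of the corresponding rays from $\phi_0$, and put $\Phi=\Psi_1$. Then $L(\phi^t)\leq\kappa t$, $\psi_c^t\leq\min\{\phi^t,\phi_0+ct\}$, and $\hat E(\Psi_c)\geq\int\min\{x,c\}\,d\vartheta(x)$. Proposition \ref{extraction} gives one $v$ such that, for all these $c$,
\[
\int(c-x)_+\,d\vartheta(x)\geq\int(c-G_v+A(v)-\kappa)_+ .
\]
Put $a=1+A(v)-\kappa$ and integrate over $c\leq1$. This gives $\int(1-x)^2d\vartheta\geq\int(a-G_v)_+^2$. By Fatou's lemma, $\inf Q\geq\kappa-\frac12+\frac12\int(1-x)^2d\vartheta\geq Q(v,a)$.
\end{proof}

Fix such a pair and put $h=(a-G_v)_+$. Along the geodesic from $v+1-a$ to $u+c$, use the convexity of $L^\NA$ and differentiate at the initial point. We obtain
\[
A(u)+c-\int h(G_u+c)\geq A(v)+1-a-\int h(G_v+1-a).
\]
Since $c$ is arbitrary, $\int h=1$; in particular $a>0$. Taking for $u$ the trivial valuation and $2v$ gives $A(v)=\int hG_v$. Then $A(u)\geq\int hG_u$ for all $u$. By Theorem \ref{fg}, $v$ is special. The two identities also give $Q(v,a)=\frac12-\frac12\int h^2$, so $\gamma(X)^2=\int(h-1)^2$ by (\ref{infQ}). If $\gamma(X)=0$, then $G_v$ is constant and $v$ is trivial.

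Let $F$ be another minimizer of $Q$. The function $(1-x)_+^2$ is convex, and strictly convex for $x<1$. Considering the midpoint of the geodesic from $v+1-a$ to $F$, we find
\[
\min\{G_F,1\}=\min\{G_v+1-a,1\}\quad\text{a.e.}
\]
Together with Lemma \ref{continuation}, this shows that the pair $(v,a)$ is unique.

If $\gamma(X)>0$, the derivation of (\ref{infQ}) shows that a filtration attains $\gamma(X)$ exactly when, after scaling and translation, it minimizes $Q$ and has $G_F\leq1$. This proves (1).

\subsection{The two degenerations}

On $X_0:=X_v$ the function $h$ becomes the weight $g=(a-A(v)-\langle\xi_v,\chi\rangle)_+$ for $T_v$. Let $u$ be a $T_v$-equivariant special test configuration of $X_0$, and take $v_\e$ from (S2). Then
\[
Q\big(v_\e,\,a-A(v)+A(v_\e)\big)=A(v)-a+\tfrac12+\tfrac12\int\big(a-A(v)-\langle\xi_v+\e\xi_u,\chi\rangle\big)_+^2\,\DH ,
\]
where $\DH$ is the Duistermaat-Heckman measure of $(X_0)_u$. This is minimal at $\e=0$, and its derivative there is $\beta_g(u)$. So $X_0$ is $g$-semistable. Testing on products shows that $g$ satisfies (\ref{balanced}) for a maximal torus containing $T_v$. Hence $g$ is the Mabuchi weight of $X_0$. This proves (2).

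Enlarge $T_v$ to a maximal torus. If $X_0$ is not $g$-polystable for it, there is a non-product special test configuration $u$ with $\beta_g(u)=0$. Its central fiber carries a torus of larger dimension. It is again $g$-semistable: for a further special degeneration $u'$, (S2) and (\ref{futaki}) give a special degeneration of $X_0$ with invariant $\e\beta_g(u')$, which must be non-negative.

After at most $n$ such steps we reach a variety $X_\infty$ which is $g$-polystable for a maximal torus. By (S2), it is the central fiber of a single special test configuration of $X_0$ with $\beta_g=0$. As before, $g$ is its Mabuchi weight. By Theorem A, $X_\infty$ admits a generalized Mabuchi soliton, and is therefore $g$-polystable for $T_v$ as well.

For uniqueness we adapt the strategy of \cite{LWX21}. Let $u_1,u_2$ be $T_v$-equivariant special test configurations of $X_0$ with $\beta_g=0$ and with $g$-polystable central fibers $X_1,X_2$. Form the divisors $B_m$ in the proof of Theorem \ref{fg} on $X_0$, with $h=g$, from eigenbases compatible with both $u_1$ and $u_2$. By Lemma \ref{complement}, $u_1$ and $u_2$ are lc places of one complement.

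Lc places of a complement give test configurations of the associated Calabi-Yau pair, and the stack of such pairs is $\Theta$-reductive (\cite{ABB23}, Theorem 1.1 and \S4). So $u_2-A(u_2)$ induces on the anticanonical ring of $X_1$ a weakly special test configuration $F$, with its anticanonical polarization. This means that $F=\min_j(w_j+c_j)$ for divisorial $w_j$ with $A(w_j)+c_j=L^\NA(F)=0$.

Passing to the graded ring preserves characters and orders, so $E_g^\NA(F)=-\beta_g(u_2)=0$. By (\ref{equality}), every $w_j$ defines a product and $G_{w_j}+c_j=G_F$ on $\{g>0\}$. By Lemma \ref{continuation} all $w_j+c_j$ coincide, so $F$ is a product. Hence $X_1$ is isomorphic to the $\Proj$ of the ring doubly graded by $u_1$ and $u_2$. That ring is symmetric in $u_1$ and $u_2$, so $X_1\simeq X_2$. This proves (3). \qed

\end{document}
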